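\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\conj}{\operatorname{conj}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf Compactness of isospectral metrics on $3$-manifolds and of isospectral conformal metrics on $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\bf Abstract}\end{center}
We prove that the closed Riemannian $3$-manifolds with a given Laplace spectrum form a compact set in the $C^\infty$ topology. In particular the spectrum determines the manifold up to finitely many diffeomorphism types. No assumption is made on the curvature, the Sobolev constant or the conformal class. We also prove that, in any conformal class with nonzero Yamabe constant on a closed $4$-manifold, the metrics with a given spectrum of the conformal Laplacian form a $C^\infty$ compact set, modulo the conformal group in the case of the sphere. There is no restriction on the Paneitz operator or on the total $Q$-curvature. Both proofs use a non-cancellation property of the wave trace. The second also extends the determinant formula to conformal factors of class $H^2$, by means of Brownian loops.

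\begin{center}
{\bf Key Words:} Isospectral sets, Wave trace, Blow-up analysis, Zeta determinant, $Q$-curvature, Conformal geometry.

\medskip
{\bf AMS subject classification: 58J53, 58J50, 58J52, 53C18}
\end{center}

\section{Introduction}

The Paneitz operator and the $Q$- and $T$-curvatures appear when one computes how the determinant of a conformally covariant operator depends on the metric. That computation was made with two questions in mind. The first is whether a conformal class contains a canonical metric. The second is how far the spectrum determines the metric. This paper deals with the second question.

The guiding case is that of a closed surface. If $g_u=e^{2u}g$ has the same area as $g$, Polyakov's formula reads
\[
\log\frac{\det(-\Delta_{g_u})}{\det(-\Delta_g)}=-\frac1{12\pi}\int\big(|\nabla u|^2+2K_gu\big)\,dV_g .
\]
Its critical points are the metrics of constant curvature. Osgood, Phillips and Sarnak used it to answer the second question too. Call a set of closed Riemannian manifolds {\em compact in $C^\infty$} if every sequence in it has a subsequence $(M_i,g_i)$, with diffeomorphisms $f_i:M\to M_i$, such that $f_i^*g_i$ converges smoothly to a metric in the set.

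\begin{thm}[\cite{ops}]\label{t:ops}
The closed surfaces with a given Laplace spectrum form a set which is compact in $C^\infty$.
\end{thm}

In dimension three, the analogous statement was proved within a fixed conformal class by Brooks, Perry and Yang \cite{bpy} and by Chang and Yang \cite{cy90}. Without the conformal restriction, Anderson \cite{an} proved it assuming a lower bound for the length of closed geodesics. Brooks, Perry and Petersen proved it assuming a bound for the Sobolev constant \cite{bpp1}, and for spectra close to that of a metric of constant curvature \cite{bpp2}. Zhou \cite{zh} proved compactness in all dimensions under a two-sided bound on the sectional curvature. To our knowledge the general three-dimensional case has remained open.

In dimension four, Branson and \O rsted \cite{bo} found the analogue of Polyakov's formula for the conformal Laplacian. Its leading part is the functional whose critical points have constant $Q$-curvature. Branson, Chang and Yang \cite{bcy} and Chang and Yang \cite{cy95} deduced that the determinant and the volume bound the conformal factor in $H^2$. They needed either the round sphere, or that the conformal invariant
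\begin{equation}\label{e:kappa}
\kappa=\int_M\Big(Q_g-\tfrac14|W_g|^2\Big)dV_g
\end{equation}
be less than $8\pi^2$, which excludes hyperbolic manifolds. Chang and Qing \cite{cq} introduced the $T$-curvature in order to carry this theory to manifolds with boundary.

For the first question, size restrictions of this kind were removed, under generic assumptions, by Djadli and Malchiodi \cite{dm} for the $Q$-curvature and by Ndiaye \cite{nd} for the $T$-curvature. For the second question the restriction on $\kappa$ remained. There is also a further gap: an $H^2$ bound is scale invariant in dimension four, and does not exclude concentration of curvature.

All manifolds below are closed and connected, and spectra are counted with multiplicity. Our main theorems are the following.

\begin{thm}\label{t:three}
The Riemannian $3$-manifolds with a given spectrum of the Laplace--Beltrami operator form a set which is compact in $C^\infty$. In particular they belong to finitely many diffeomorphism types. The same holds for the spectrum of the conformal Laplacian.
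\end{thm}

\begin{thm}\label{t:four}
Let $(M,g)$ be a $4$-manifold with nonzero Yamabe constant. Let $g_i=e^{2u_i}g$ be smooth metrics whose conformal Laplacians all have the same spectrum. If $(M,g)$ is not conformal to the round sphere, then $(u_i)$ is bounded in $C^k(M)$ for every $k$. On the round sphere the same holds after pulling back each $g_i$ by a conformal diffeomorphism.
\end{thm}

\begin{rem}
a) The assumption of Theorem \ref{t:four} is conformally invariant. It allows any value of $\kappa$, and any kernel or negative spectrum of the Paneitz operator. It also allows a kernel for the conformal Laplacian when the Yamabe constant is negative.\\
b) In dimension four we do not treat classes with zero Yamabe constant, manifolds with boundary, or the Laplace--Beltrami operator. For the last, see \cite{gu93,xu} for results under extra hypotheses.
\end{rem}

Both theorems rely on a statement valid in every dimension. Let $A_g=-\Delta_g+qR_g$ with $q\in\R$, and let
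\[
\mathcal W_g(t)=\Tr\cos\big(t\sqrt{A_g}\big)
\]
be the wave trace, a distribution determined by the spectrum. Its singularities at $t>0$ are lengths of closed geodesics, but contributions of different geodesics might cancel. Let $\ell_g$ be the length of a shortest nonconstant geodesic loop, and $\conj(g)$ the conjugate radius.

\begin{thm}\label{t:wave}
If $\ell_g<\conj(g)$, then $\ell_g$ lies in the singular support of $\mathcal W_g$. Consequently there is $t_0>0$, depending only on the spectrum, such that
\begin{equation}\label{e:inj}
\inj(g)\ge\tfrac12\min\{\conj(g),\,t_0\}.
\end{equation}
\end{thm}

Non-cancellation is classical for generic metrics and in negative curvature \cite{cdv,dg}. Here the geodesics may be arbitrarily degenerate, and no bound on the geometry is assumed.

Let us describe the proofs. We rescale an isospectral sequence so that its maximal curvature is one. By \eqref{e:inj} the rescaled manifolds do not collapse. As in the works quoted above, the heat invariants then control all derivatives of the curvature by its $L^2$ norm. In dimension three this norm tends to zero under rescaling, which proves Theorem \ref{t:three}.

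In dimension four we learn only that a definite amount of $L^2$ curvature concentrates. To exclude this we bound $u_i$ in $H^2$ and pass to a weak limit $u$, which has the same spectrum. The main step is to show that the spectrum of the non-smooth metric $e^{2u}g$ still determines the Branson--\O rsted functional of $u$. Then no energy is lost in the limit, and the convergence is strong. This step uses the invariance of the Brownian loop measure under time change \cite{lj}. See \cite{apps} for the link between that measure and determinants on surfaces, and \cite{sz} for the related fact that the heat trace detects the regularity of a potential.

\section{Notation and Preliminaries}

This section fixes the notation and records what we need about heat invariants and determinants. We use $\Delta_g\le0$. The letters $C$ and $c$ denote positive constants which may change from line to line. We set
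\[
\Lambda=\max_M|Rm|,\qquad E_j=\int_M|\nabla^jRm|^2dV_g .
\]
The heat invariants $a_k$ are defined by $\Tr e^{-tA_g}\sim(4\pi t)^{-n/2}\sum_ka_kt^k$. We need $q=0$, and the conformal values $q=\frac18$ for $n=3$ and $q=\frac16$ for $n=4$. One has $a_0=\Vol(M,g)$, and for $n=3$
\begin{equation}\label{e:a2}
a_2=\frac1{360}\int_M\Big(5(1-6q)^2R^2+6\big|Ric-\tfrac R3g\big|^2\Big)dV_g .
\end{equation}
By a {\em cubic term} of weight $2k$ we mean the integral of a universal linear combination of complete contractions of $\nabla^{j_1}Rm\otimes\dots\otimes\nabla^{j_m}Rm$, with $m\ge3$ and $\sum(j_a+2)=2k$. By \cite{gi,bgo}, for $k\ge3$ and up to a cubic term,
\begin{equation}\label{e:ak}
a_k=\frac{(-1)^k}{2^{k+1}\cdot1\cdot3\cdots(2k+1)}\int_M\Big(b_k|\nabla^{k-2}R|^2+2|\nabla^{k-2}Ric|^2\Big)dV_g,
\end{equation}
where $b_k=k^2-k-1-4(2k+1)(k-1)q+4(4k^2-1)q^2$.

\begin{lem}\label{l:heat}
For $q\in\{0,\frac18,\frac16\}$ and $j\ge1$ one has $E_j\le C\big(|a_{j+2}|+\Lambda^jE_0\big)$, with $C=C(n,j)$.
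\end{lem}

\begin{proof}
Put $k=j+2$. For the three values of $q$, the number $b_k$ equals
\[
k^2-k-1,\qquad \tfrac14k^2-\tfrac12k-\tfrac9{16},\qquad \tfrac19(k-4)(k+1).
\]
In each case $b_k>-\frac12$. The second Bianchi identity and integration by parts give $E_j=\int(4|\nabla^jRic|^2-|\nabla^jR|^2)$ up to a cubic term. So, up to a cubic term, the integral in \eqref{e:ak} is
\[
\tfrac12E_j+\big(b_k+\tfrac12\big)\int|\nabla^jR|^2\ \ge\ \tfrac12E_j .
\]

We now use Hamilton's inequalities \cite[Section 12]{ha}, whose constants do not depend on the metric. For $0\le i\le l$ and $l\ge1$ they read
\[
\|\nabla^iRm\|_{L^{2l/i}}\le C\Lambda^{1-i/l}E_l^{\,i/2l},\qquad E_i\le CE_l^{\,i/l}E_0^{\,1-i/l}.
\]
A contraction with $m$ factors contains $2l$ derivatives, where $l=k-m$. Integrating by parts, we may assume that no factor has more than $l$ of them. By H\"older's inequality its integral is at most $C\Lambda^{m-2}E_l$; this is also true for $l=0$. Since $l=j-(m-2)<j$, interpolation and Young's inequality bound this by $\varepsilon E_j+C_\varepsilon\Lambda^jE_0$. The lemma follows.
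\end{proof}

Now let $n=4$. Write $L=-\Delta_g+\frac16R_g$, and let $L_u=e^{-3u}Le^u$ be the conformal Laplacian of $g_u=e^{2u}g$. The $Q$-curvature and the Paneitz operator are given by
\[
Q=-\tfrac1{12}\big(\Delta R-R^2+3|Ric|^2\big),\qquad
(Pu,u)=\int_M\Big((\Delta u)^2+\tfrac23R|\nabla u|^2-2Ric(\nabla u,\nabla u)\Big)dV_g .
\]
They satisfy $Pu+2Q_g=2Q_{g_u}e^{4u}$. The heat kernel $H_t$ of $L$ satisfies
\begin{equation}\label{e:diag}
H_t(x,x)=(4\pi t)^{-2}+\alpha_g(x)+O(t),\qquad 2880\pi^2\alpha_g=|W|^2-4Q+\tfrac23\Delta R .
\end{equation}
There is no term of order $t^{-1}$, and $\mathcal A=\int\alpha_g\,dV_g$ is conformally invariant. For $u\in H^2(M)$ set
\begin{align*}
F(u)&=(Pu,u)+\int_M(4Q-|W|^2)u\,dV_g+\frac1{18}\int_M\Big(\big(R-6\Delta u-6|\nabla u|^2\big)^2-R^2\Big)dV_g,\\
\mathcal G(u)&=\log\det\Big(\int_Me^{2u}\phi_a\phi_b\,dV_g\Big).
\end{align*}
Here $(\phi_a)$ is an orthonormal basis of $\ker L$, and $\mathcal G=0$ if the kernel is trivial. For smooth $u$ let $\zeta_u(s)=\sum|\lambda_j|^{-s}$, the sum running over the nonzero eigenvalues of $L_u$. The next lemma is the formula of \cite{bo}; we recall its proof in order to include the kernel.

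\begin{lem}\label{l:det}
For smooth $u$ one has $\ \zeta_0'(0)-\zeta_u'(0)=\dfrac{F(u)}{1440\pi^2}+\mathcal G(u)$.
\end{lem}

\begin{proof}
The operator $L_{\tau u}$ is unitarily equivalent to $e^{-\tau u}Le^{-\tau u}$. Let $\Pi$ be the orthogonal projection on its kernel. First order perturbation theory gives
\[
\frac d{d\tau}\zeta_{\tau u}'(0)=2\int u\,\alpha_{g_{\tau u}}dV_{g_{\tau u}}-2\Tr(u\Pi),\qquad 2\Tr(u\Pi)=\frac d{d\tau}\mathcal G(\tau u).
\]
Integrate over $\tau\in[0,1]$. Use \eqref{e:diag}, the transformation law of $Q$, and the identity $\frac d{d\tau}\int R^2dV=-12\int u\Delta R\,dV$ for the metrics $g_{\tau u}$.
\end{proof}

Finally we recall the Adams--Fontana inequality \cite{fo}. With $\bar u$ the mean value of $u$,
\begin{equation}\label{e:adams}
\log\int_Me^{4(u-\bar u)}dV_g\le\frac1{8\pi^2}\int_M(\Delta u)^2dV_g+C .
\end{equation}
Hence, for every $p\in\R$, the map $u\mapsto e^{pu}$ sends weakly convergent sequences in $H^2$ to convergent sequences in $L^2$.

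\section{Proof of Theorem \ref{t:wave}}

The point of this section is that, before the first conjugate point, all geodesic loops enter the wave kernel with the same sign. We divide the proof into three steps. Let $\chi_+^a(\tau)=\tau_+^a/\Gamma(a+1)$, continued analytically in $a$, so that $\chi_+^a*\chi_+^b=\chi_+^{a+b+1}$.

\medskip\noindent{\bf Step 1: the trace before the conjugate radius.}
Fix $r<\conj(g)$ and $k\in\mathbb N$. For $N$ large and $0<t<r$, the kernel of $\cos(t\sqrt{A_g})$ is
\begin{equation}\label{e:had}
t\sum_{\substack{v\in T_xM,\ |v|<r\\ \exp_xv=y}}\ \sum_{j=0}^NU_j(x,v)\,\chi_+^{\,j-\frac{n+1}2}\big(t^2-|v|^2\big)+\mathcal R_N(t,x,y).
\end{equation}
Here $\mathcal R_N$ is of class $C^k$, the $U_j$ are smooth for $|v|\le r$, and
\[
U_0(x,v)=\pi^{-\frac{n-1}2}\,|\det d_v\exp_x|^{-1/2}>0 .
\]
This is Hadamard's parametrix \cite[Section 17.4]{ho}, used as in \cite{be}. Indeed $\exp_x$ is a local diffeomorphism on the ball $\{|v|\le r\}$. For the metric $\exp_x^*g$, the coordinates $v$ are normal coordinates on the whole ball. So the transport equations can be solved there, and the resulting parametrix is supported in $\{|v|\le t\}$. Push it forward by $\exp_x$. The map $(x,v)\mapsto(x,\exp_xv)$ is a local diffeomorphism, so the error has as many derivatives in $(t,x,y)$ as we wish when $N$ is large. Duhamel's principle then gives \eqref{e:had}.

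Put $y=x$ and integrate over $M$. The terms with $v=0$ are smooth for $t>0$. The other terms live on
\[
\mathcal L=\{(x,v):\ 0<|v|<r,\ \exp_xv=x\},
\]
which projects to $M$ by a local diffeomorphism with fibres of bounded cardinality. Let $\nu_j$ be the image of the measure $U_j\,dV_g$ on $\mathcal L$ under $(x,v)\mapsto|v|^2$. These are finite measures supported in $[\ell_g^2,\infty)$. Since $U_0$ has a positive lower bound, $\nu_0\ge0$ and $|\nu_j|\le C_j\nu_0$. We obtain
\begin{equation}\label{e:trace}
\mathcal W_g(t)-t\,f(t^2)\in C^k(0,r),\qquad\text{where}\quad f=\sum_{j=0}^N\chi_+^{\,j-\frac{n+1}2}*\nu_j .
\end{equation}

\medskip\noindent{\bf Step 2: the shortest loop gives a singularity.}
Assume $\ell=\ell_g<\conj(g)$, and take $r>\ell$ and $k=n+1$. Suppose that $\mathcal W_g$ is smooth near $\ell$. By \eqref{e:trace}, $f$ is $C^{n+1}$ near $\ell^2$. It vanishes to the left of $\ell^2$, so $f(\ell^2+\varepsilon)=O(\varepsilon^{n+1})$. The same bound holds for the convolution of $f$ with $\chi_+^{(n-1)/2}$. For almost every small $\varepsilon>0$, this convolution takes at $\ell^2+\varepsilon$ the value
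\[
\sum_{j=0}^N\frac1{j!}\int_{[\ell^2,\ell^2+\varepsilon]}(\ell^2+\varepsilon-\sigma)^j\,d\nu_j(\sigma)=\big(1+O(\varepsilon)\big)\,\nu_0\big([\ell^2,\ell^2+\varepsilon]\big).
\]
On the other hand, choose $(p,v_0)\in\mathcal L$ with $|v_0|=\ell$. Near this point $\mathcal L$ is the graph of a smooth vector field $v(x)$, and $|v(x)|^2\le\ell^2+Cd(x,p)$. Hence $\nu_0([\ell^2,\ell^2+\varepsilon])\ge c\,\varepsilon^n$. This is a contradiction.

\medskip\noindent{\bf Step 3: the injectivity radius.}
Fix one metric $g_0$ with the given spectrum, and put $t_0=\inj(g_0)$. For $g_0$ and $r<t_0$ the set $\mathcal L$ is empty. So by \eqref{e:trace} the common wave trace is smooth on $(0,t_0)$. By Step 2, every metric $g$ with this spectrum has $\ell_g\ge\min\{\conj(g),t_0\}$. Klingenberg's formula $\inj(g)=\min\{\conj(g),\ell_g/2\}$ now gives \eqref{e:inj}. \qed

\section{Proof of Theorem \ref{t:three}}

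In this section we analyse an isospectral sequence at the scale of its maximal curvature. The analysis covers dimension four as well, since it will be used again in Section 5.

\begin{pro}\label{p:blow}
Let $n\in\{3,4\}$ and $q\in\{0,\frac18,\frac16\}$. Let $(M_i,g_i)$ be $n$-manifolds on which the operators $A_{g_i}$ have the same spectrum, and assume $E_0(g_i)\le C$.\\
a) If $\Lambda(g_i)$ is bounded, then all covariant derivatives of the curvature are uniformly bounded, and $\inj(g_i)\ge c$.\\
b) If $\Lambda(g_i)\to\infty$, then $n=4$, and there are balls $B_i\subset M_i$ with
\[
\Vol(B_i,g_i)\to0,\qquad\int_{B_i}|Rm_{g_i}|^2dV_{g_i}\ge c .
\]
\end{pro}

\begin{proof}
Put $\rho_i=\max\{\Lambda(g_i),1\}$ and $\hat g_i=\rho_ig_i$, so that $|Rm_{\hat g_i}|\le1$. By Rauch's theorem $\conj(g_i)\ge\pi\rho_i^{-1/2}$. Applying \eqref{e:inj} to $g_i$ and rescaling, we get
\[
\inj(\hat g_i)\ge\tfrac12\min\{\pi,t_0\}.
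\]
So the Sobolev inequalities hold for $\hat g_i$ with uniform constants.

The heat invariants of $g_i$ do not depend on $i$. Lemma \ref{l:heat} gives $E_j(g_i)\le C_j\rho_i^{\,j}$, and therefore
\[
E_j(\hat g_i)=\rho_i^{\frac n2-2-j}E_j(g_i)\le C_j\,\rho_i^{\frac n2-2}.
\]
By Kato's inequality and the embedding $H^3\subset L^\infty$,
\begin{equation}\label{e:sup}
\max|\nabla^jRm_{\hat g_i}|^2_{\hat g_i}\le C_j\,\rho_i^{\frac n2-2}\qquad\text{for all }j\ge0 .
\end{equation}
This proves a).

In case b) we have $\max|Rm_{\hat g_i}|=1$ for large $i$. This contradicts \eqref{e:sup} if $n=3$. If $n=4$, then \eqref{e:sup} with $j=1$ shows that $|Rm_{\hat g_i}|\ge\frac12$ on a $\hat g_i$-ball $B_i$ of fixed small radius. Its $\hat g_i$-volume is bounded above and below. Since $\int|Rm|^2dV$ is scale invariant in dimension four, b) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:three}]
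Let $(M_i,g_i)$ be isospectral $3$-manifolds, with $q=0$ or $q=\frac18$. In dimension three the Ricci tensor determines the curvature, so \eqref{e:a2} bounds $E_0(g_i)$. By Proposition \ref{p:blow} b) the curvature is uniformly bounded. By a), so are all its derivatives, and the injectivity radius is bounded below. The volume is fixed, so the diameter is bounded. The Cheeger--Gromov theorem gives a subsequence converging smoothly modulo diffeomorphisms. The limit has the same spectrum, by the min-max principle.
\end{proof}

\section{Proof of Theorem \ref{t:four}}

This section has four subsections. The first gives the bound in $H^2$. The second introduces truncated determinants, which make sense for every $u\in H^2$. The third proves the main estimate on them. The fourth deduces strong convergence and concludes. Norms and integrals refer to the fixed metric $g$ unless stated otherwise.

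\subsection{The bound in $H^2$}

\begin{pro}\label{p:h2}
Under the assumptions of Theorem \ref{t:four}, the sequence $(u_i)$ is bounded in $H^2$, after conformal diffeomorphisms in the case of the sphere.
\end{pro}

\begin{proof}
Let $u=u_i$ and $v=u-\bar u$. The volume $\int e^{4u}$ is fixed, so
\begin{equation}\label{e:mean}
\bar u=C-\tfrac14\log\int e^{4v},
\end{equation}
and $\bar u$ is bounded above by Jensen's inequality. By Lemma \ref{l:det}, $F(u)+1440\pi^2\mathcal G(u)$ is fixed. Set
\[
X_1=\int(\Delta v)^2,\qquad X_2=\int\big(\Delta v+|\nabla v|^2\big)^2 .
\]
We have $\int|\nabla v|^4\le2(X_1+X_2)$, hence $\int|\nabla v|^2\le C(X_1+X_2)^{1/2}$. With $\kappa$ as in \eqref{e:kappa}, it follows that
\begin{equation}\label{e:coer}
F(u)\ge X_1+2X_2-C(X_1+X_2)^{1/2}+4\kappa\bar u .
\end{equation}
By \eqref{e:mean} and \eqref{e:adams} it is enough to bound $X_1$.

{\em Positive Yamabe constant.} Here $\mathcal G=0$. If $g$ is not conformal to the round sphere, then $\kappa\le\int Q<8\pi^2$ by Gursky's theorem \cite{gu99}. So \eqref{e:mean} and \eqref{e:adams} give $4\kappa\bar u\ge-\theta X_1-C$ with $\theta<1$, and \eqref{e:coer} bounds $X_1$.

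On the round sphere $\kappa=8\pi^2$. As in \cite{bcy}, we move the centre of mass of $e^{4u}dV_g$ to the origin of $\R^5$ by a conformal diffeomorphism. Then two uniformly separated sets each carry a fixed fraction of the volume. The improved inequality \cite[Lemmas 2.2 and 2.3]{dm} gives $\log\int e^{4v}\le\frac1{12\pi^2}(Pv,v)+C$, and we conclude in the same way.

{\em Negative Yamabe constant.} Fix $f$ with $\int fLf<0$. The lowest eigenvalue $\lambda<0$ of $L_u$ does not depend on $i$, and
\[
\lambda\le\frac{\int fLf}{\int e^{2u}f^2}.
\]
Hence $\int e^{2u}\ge c$. As $\int e^{4u}$ is fixed, the Cauchy--Schwarz inequality gives a set $S$ of measure at least $c$ on which $u\ge-C$. Averaging $\bar u=u-v$ over $S$ gives $|\bar u|\le C+CX_1^{1/2}$.

A nonzero element of $\ker L$ vanishes only on a null set, and $\ker L$ has finite dimension. So $\int_S\phi^2\ge c\int\phi^2$ for all $\phi\in\ker L$, where $c$ depends only on $g$ and on the lower bound for the measure of $S$. Thus $\mathcal G(u)\ge-C$, so $F(u)\le C$, and \eqref{e:coer} bounds $X_1$.
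\end{proof}

The hypothesis on the Yamabe constant will not be used again.

\subsection{Truncated determinants}

For $u\in H^2$, let $\lambda_1(u)\le\lambda_2(u)\le\cdots$ be the eigenvalues of the problem $Lf=\lambda e^{2u}f$, $f\in H^1$. For smooth $u$ these are the eigenvalues of $L_u$. The dimension of the kernel does not depend on $u$.

\begin{lem}\label{l:eig}
Each $\lambda_j$ is continuous under weak convergence in $H^2$. On every bounded subset of $H^2$ there are constants $\mu,c,C$ such that $\lambda_j+\mu\ge cj^{1/4}$ and, for smooth $u,\xi$ and $0<T\le e$,
\begin{equation}\label{e:crude}
\big|\Tr\big(\xi e^{-TL_u}\big)\big|\le CT^{-5}\|\xi\|_{L^4}.
\end{equation}
\end{lem}

\begin{proof}
Put $b_u(f)=\int e^{2u}f^2$. The set $\{u<-m\}$ has small measure when $m$ is large, uniformly in $u$. By the Sobolev inequality this gives $\int f^2\le\varepsilon\|f\|_{H^1}^2+C_\varepsilon b_u(f)$. So for a suitable $\mu$ the form $\int fLf+\mu b_u(f)$ is uniformly equivalent to $\|f\|^2_{H^1}$. The numbers $(\lambda_j+\mu)^{-1}$ are the max-min values of $b_u$ relative to this form. Their continuity follows from
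\[
|b_u(f)-b_{u'}(f)|\le C\|e^{2u}-e^{2u'}\|_{L^2}\|f\|_{H^1}^2 .
\]

Next, $b_u(f)\le\|e^{2u}\|_{L^4}\|f\|_{L^{8/3}}^2\le C\|f\|_{L^2}\|f\|_{H^1}$. If $f$ is orthogonal to the first $j-1$ eigenfunctions of $\Delta_g$, then $\|f\|_{L^2}\le Cj^{-1/4}\|f\|_{H^1}$. This gives the lower bound for $\lambda_j+\mu$.

Finally, an eigenfunction with $b_u(f_j)=1$ satisfies
\[
\Big|\int\xi e^{2u}f_j^2\Big|\le C\|\xi\|_{L^4}\|f_j\|_{H^1}^2\le C\|\xi\|_{L^4}(\lambda_j+\mu).
\]
Multiplying by $e^{-T\lambda_j}$ and summing gives \eqref{e:crude}.
\end{proof}

Fix a smooth function $\psi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $K\ge1$ put $\psi_K(\sigma)=\psi(\sigma)-\psi(\sigma/K+2)$, which is supported in $[-2K,1]$. Define
\[
D_K(u)=\int_0^\infty\psi_K(\log T)\Big(\sum_je^{-T\lambda_j(u)}-\frac{\int e^{4u}}{(4\pi T)^2}-\mathcal A\Big)\frac{dT}T .
\]
By Lemma \ref{l:eig}, $D_K$ is continuous under weak convergence in $H^2$. For smooth $u$ the bracket is $O(T)$, so $D(u)=\lim_{K\to\infty}D_K(u)$ exists.

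\begin{lem}\label{l:N}
There is a functional $N$ on $H^2$, continuous under weak convergence, such that for smooth $u$
\begin{equation}\label{e:N}
D(u)=N(u)-\frac{F(u)}{1440\pi^2}.
\end{equation}
\end{lem}

\begin{proof}
For $\lambda\ne0$, the function $\Gamma(s)|\lambda|^{-s}-\int_0^\infty\psi(\log T)T^{s-1}e^{-T\lambda}dT$ extends holomorphically to $s=0$. Its value $h(\lambda)$ there is continuous on $\R\setminus\{0\}$ and decays exponentially as $\lambda\to+\infty$. Sum over the nonzero eigenvalues and compare constant terms at $s=0$. This gives
\[
\zeta_u'(0)=D(u)+\sum_{\lambda_j\neq0}h(\lambda_j(u))+c_1\int e^{4u}+c_2,
\]
with real constants $c_1,c_2$ independent of $u$. Now apply Lemmas \ref{l:det} and \ref{l:eig}.
\end{proof}

For smooth $u$ and $\xi$ put
\[
\Theta_u(T;\xi)=\Tr\big(\xi e^{-TL_u}\big)-(4\pi T)^{-2}\int\xi e^{4u}.
\]
Since $L_u$ is unitarily equivalent to $e^{-u}Le^{-u}$, the derivative of $\Theta_u(T;1)$ with respect to $u$ in the direction $\xi$ is $-2T\partial_T\Theta_u(T;\xi)$. Hence
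\begin{equation}\label{e:dD}
dD_K(u)[\xi]=2\int_0^\infty(\psi'-\varphi_K)(\log T)\,\Theta_u(T;\xi)\,\frac{dT}T,
\end{equation}
where $\varphi_K(\sigma)=K^{-1}\psi'(\sigma/K+2)$. The function $\varphi_K$ is supported in $[-2K,-K]$, and
\begin{equation}\label{e:phi}
|\varphi_K^{(j)}|\le C_jK^{-1-j}.
\end{equation}

\subsection{The main estimate}

In this subsection we bound \eqref{e:dD} uniformly in $K$.

\begin{pro}\label{p:key}
For every $B$ there is a constant $C$ with the following property. If $K\ge1$ and $u,\xi$ are smooth, with $\|u\|_{H^2}\le B$ and $\|u\|_{L^\infty}\le K/4$, then
\[
|dD_K(u)[\xi]|\le C\big(\|\xi\|_{H^2}+K^{-1}\|\xi\|_{L^\infty}\big).
\]
\end{pro}

Let $\PP_t$ be the Brownian loop measure of $L$ of duration $t$, with loops parametrized by $\R/\mathbb Z$. It is the positive measure on continuous loops $\gamma$ in $M$ for which the law of $(\gamma_{s_1},\dots,\gamma_{s_m})$, with $0\le s_1<\dots<s_m<1$, is
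\[
\prod_{a=1}^mH_{t(s_{a+1}-s_a)}(x_a,x_{a+1})\,dV(x_a),\qquad x_{m+1}=x_1,\quad s_{m+1}=s_1+1 .
\]
It is invariant under rotation of the parameter. We write $\PP_t[\,\cdot\,]$ for the integral against $\PP_t$, and $\la f\ra=\int_0^1f(\gamma_s)\,ds$. The next lemma is a form of invariance under time change.

\begin{lem}\label{l:time}
Let $u,\xi$ be smooth, $w=2u$ and $\varphi\in C_c(\R)$. Then
\[
\int_0^\infty\varphi(\log T)\Tr\big(\xi e^{-TL_u}\big)\frac{dT}T=\int_0^\infty\PP_t\Big[\varphi\big(\log t+\log\la e^w\ra\big)\frac{\la\xi e^w\ra}{\la e^w\ra}\Big]\frac{dt}t .
\]
\end{lem}

\begin{proof}
We may assume $\xi\ge0$. Both sides then integrate $\varphi(\log T)$ against a positive measure in $T$, where $T=t\la e^w\ra$ on the right. By uniqueness for the Laplace transform, it suffices to compare the integrals of $T^3e^{-\mu T}$ for large $\mu$.

Put $V=e^w$ and $G_\mu=(L+\mu V)^{-1}$. Since $(L_u+\mu)^{-1}=e^{-u}G_\mu Ve^u$, the left side gives $2\Tr\big(\xi(G_\mu V)^3\big)$. By the Feynman--Kac formula the right side gives
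\[
\int_0^\infty\Tr\big(\xi V\,\partial_\mu^2e^{-t(L+\mu V)}\big)dt=\Tr\big(\xi V\,\partial_\mu^2G_\mu\big)=2\Tr\big(\xi(G_\mu V)^3\big).\qedhere
\]
\end{proof}

Next we estimate the increments of an $H^2$ function along a loop. Let $0<t\le1$ and $\QQ_t=(4\pi t)^2\PP_t$, a measure of bounded mass. Let $z=(z^1,z^2):M\to\R^2$ be smooth, and put $\delta_s=z(\gamma_s)-z(\gamma_0)$.

\begin{lem}\label{l:mom}
The following hold uniformly in $t,s,s_1,s_2,s_3$, with constants depending only on $g$, on $\beta$ and on a bound for $\|z\|_{H^2}$.\\
a) For every $\beta\ge0$, $\ \QQ_t\big[|\delta_s|^4e^{\beta|\delta_s|}\big]\le Ct^2$.\\
b) For every bounded function $G$ on $M$, $\ \big|\QQ_t\big[G(\gamma_0)\delta^a_{s_1}\delta^b_{s_2}\delta^c_{s_3}\big]\big|\le Ct^2\|G\|_{L^\infty}$.\\
c) For every smooth symmetric matrix function $G_{ab}$, with $\|G\|_*=\|G\|_{L^\infty}+\|\nabla^2G\|_{L^2}$,
\[
\QQ_t\big[G_{ab}(\gamma_0)\delta_s^a\delta_s^b\big]=2s(1-s)t\int G_{ab}\,\nabla z^a\!\cdot\!\nabla z^b+O\big(t^2\|G\|_*\big).
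\]
\end{lem}

\begin{proof}
We use two standard facts about the heat kernel for $\tau\le1$. First, $H_\tau\le C\tau^{-2}e^{-d^2/5\tau}$. Second, in normal coordinates on a ball of fixed small radius $r_0$,
\begin{equation}\label{e:loc}
H_\tau(y,y')\,dV(y')=\Big(p_\tau(y-y')+O\big((\tau+|y|^2+|y'|^2)\,p_{2\tau}(y-y')\big)\Big)dy',
\end{equation}
where $p_\tau$ is the Euclidean heat kernel. Put $\epsilon^2=s(1-s)t$. By the first fact, the law of $(\gamma_0,\gamma_s)$ under $\QQ_t$ has density at most $C\epsilon^{-4}e^{-d^2/5\epsilon^2}$. In particular the region $d(\gamma_0,\gamma_s)\ge r_0$ contributes exponentially small errors below.

a) On a small ball $U$ of radius $r$, the Sobolev--Poincar\'e and Trudinger inequalities for $W^{1,4}$ give
\[
\iint_{U\times U}|z(x)-z(y)|^4e^{\beta|z(x)-z(y)|}\le Cr^8\int_U|\nabla z|^4 .
\]
Sum over a covering with bounded overlap, and use $H^2\subset W^{1,4}$. The integral over $\{d(x,y)\le r\}$ is then at most $Cr^8$, and this remains true for large $r$. Summing over $r=2^m\epsilon$ against the Gaussian density gives the bound $C\epsilon^4$.

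For b) and c) we use the unit sphere bundle $SM$ and its Liouville measure. For a function $f$ on $M$, let $f(r)$ be the function on $SM$ obtained by evaluating $f$ at time $r$ along geodesics. The measure is invariant under the geodesic flow and under reversal of direction. With $\dot z=dz(r)/dr$, this gives in $L^2(SM)$
\begin{equation}\label{e:flow}
\|\dot z(r)\|\le C,\qquad\|\dot z(r)-\dot z(r')\|\le C|r-r'|,\qquad\|G(r)+G(-r)-2G(0)\|\le Cr^2\|G\|_* .
\end{equation}

b) Let $Y_s=\exp_{\gamma_0}^{-1}\gamma_s$ if $d(\gamma_0,\gamma_s)<r_0$, and $Y_s=0$ otherwise. Let $l_s=dz_{\gamma_0}(Y_s)$. In $L^4(\QQ_t)$ both $\delta_s$ and $l_s$ are $O(t^{1/2})$. By \eqref{e:flow} and polar coordinates, $\delta_s-l_s$ is $O(t)$ in $L^2(\QQ_t)$. By H\"older's inequality we may therefore replace each $\delta_{s_i}$ by $l_{s_i}$, with an error $O(t^2\|G\|_{L^\infty})$.

Now fix $\gamma_0=x$. The Euclidean Brownian bridge is symmetric, so its third moments vanish. By \eqref{e:loc}, the third moments of $(Y_{s_1},Y_{s_2},Y_{s_3})$ are $O(t^{5/2})$, uniformly in $x$. Since $\int|\nabla z|^3\le C$, this proves b).

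c) Regard $G$ as a symmetric bilinear form. For $r_1,r_2\in[0,r]$ put $p_i=\dot z(r_i)$, and write
\[
2G(p_1,p_2)=G(p_1,p_1)+G(p_2,p_2)-G(p_1-p_2,p_1-p_2).
\]
The two invariances give
\[
\int_{SM}G(0)(p_i,p_i)=\int_{SM}\tfrac12\big(G(r_i)+G(-r_i)\big)\big(\dot z(0),\dot z(0)\big).
\]
Use \eqref{e:flow} and $\|\dot z(0)\|_{L^4}\le C$, and integrate in $r_1,r_2$. We find
\[
\int_{SM}G(0)\big(z(r)-z(0),z(r)-z(0)\big)=r^2\int_{SM}G(0)\big(\dot z(0),\dot z(0)\big)+O\big(r^4\|G\|_*\big).
\]
By \eqref{e:loc}, the law of $(\gamma_0,Y_s)$ under $\QQ_t$ has density $p_{\epsilon^2}(y)+O\big((t+|y|^2)p_{2\epsilon^2}(y)\big)$ on $0<|y|<r_0$. The error term contributes $O(t^2\|G\|_{L^\infty})$, by the first bound in \eqref{e:flow}. Integrating the main term in polar coordinates gives c), because $p_{\epsilon^2}$ has covariance $2\epsilon^2\,\mathrm{Id}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
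By homogeneity we may assume $\|\xi\|_{H^2}\le1$ and $|\xi|\le K$. The part of \eqref{e:dD} containing $\psi'$ is bounded, by \eqref{e:crude}. It remains to bound
\[
I=\int_0^\infty\varphi_K(\log T)\,\Theta_u(T;\xi)\,\frac{dT}T .
\]
Put $w=2u$ and $z=(w,\xi)$. For each $t$ let $\varphi(\sigma)=\varphi_K(\log t+\sigma)$, and set
\[
J=\varphi\big(\log\la e^w\ra\big)\frac{\la\xi e^w\ra}{\la e^w\ra}-\la\varphi(w)\xi\ra .
\]
We have $\PP_t[\la\varphi(w)\xi\ra]=\int H_t(x,x)\varphi(w)\xi$. The substitution $T=te^{w(x)}$ turns the volume term of $\Theta_u$ into the integral of $(4\pi t)^{-2}\varphi(w)\xi$. So Lemma \ref{l:time} gives
\begin{equation}\label{e:I}
I=\int_0^\infty\Big(\PP_t[J]+\int_M\big(H_t(x,x)-(4\pi t)^{-2}\big)\varphi(w)\xi\Big)\frac{dt}t .
\end{equation}
Since $|w|\le K/2$, the integrand vanishes unless $\log t\in[-\frac52K,-\frac12K]$. Errors of size $O(K^{-1})$ in the integrand therefore contribute $O(1)$ to $I$. The second term in \eqref{e:I} is such an error, by \eqref{e:diag} and \eqref{e:phi}.

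To treat $J$, replace $z(\gamma_s)$ by $z(\gamma_0)+\tau\delta_s$ and apply Taylor's formula in $\tau\in[0,1]$. The terms of order $0$ and $1$ vanish, so $J=J_2+J_3+J_4$, where $J_4$ is the remainder. A direct computation gives
\[
J_2=\frac12\int_0^1\!\!\int_0^1G_{ab}\big(z(\gamma_0)\big)\,(\delta_s-\delta_{s'})^a(\delta_s-\delta_{s'})^b\,ds\,ds',
\]
where
\[
G_{11}=\tfrac12\,\xi\,(\varphi'-\varphi'')(w),\qquad G_{12}=G_{21}=\tfrac12(\varphi-\varphi')(w),\qquad G_{22}=0 .
\]
The term $J_3$ is a finite sum of averages of monomials $\delta^a_{s_1}\delta^b_{s_2}\delta^c_{s_3}$. Their coefficients are linear combinations of $\varphi^{(j)}(w)$ with $j\ge0$ and of $\xi\varphi^{(j)}(w)$ with $j\ge1$, evaluated at $\gamma_0$. By \eqref{e:phi} and $|\xi|\le K$, such coefficients and their derivatives with respect to $z$ are $O(K^{-1})$.

We claim that, for a numerical constant $\beta$,
\begin{equation}\label{e:J4}
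|J_4|\le CK^{-1}\int_0^1|\delta_s|^4e^{\beta|\delta_s|}\,ds .
\end{equation}
Indeed, consider the $\tau$-derivatives of positive order of $\log\la e^w\ra$ and of $\la\xi e^w\ra/\la e^w\ra$. They are polynomials in $\tau$ and in the moments of $\delta$ for the probability measure proportional to $e^{\tau\delta^1_s}ds$. The density of this measure is at most $e^{|\delta_s|}\la e^{|\delta|}\ra$. In the fourth derivative of $J$, each term has degree $4$ or $5$ in $\delta$. A factor of size $K$ occurs only next to a derivative of $\varphi$. Now \eqref{e:J4} follows from H\"older's inequality and from Chebyshev's inequality $\la f_1(|\delta|)\ra\la f_2(|\delta|)\ra\le\la f_1f_2(|\delta|)\ra$ for increasing $f_1,f_2$.

By Lemma \ref{l:mom} a) and b), we get $\QQ_t[J_3+J_4]=O(t^2/K)$. In $J_2$ we replace $G_{ab}(z(\gamma_0))$ by $G_{ab}(z(\gamma_{s'}))$. By Taylor's formula the difference consists of cubic terms as in $J_3$ and a remainder bounded as in \eqref{e:J4}. So it also contributes $O(t^2/K)$. We can now rotate the loop so that $s'=0$, and apply Lemma \ref{l:mom} c). Here
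\[
\|G\circ z\|_*\le CK^{-1}\big(1+\|\nabla^2z\|_{L^2}+\|\nabla z\|_{L^4}^2\big)\le CK^{-1}.
\]
The result is
\[
\PP_t[J]=\frac1{96\pi^2t}\int_MG_{ab}(z)\,\nabla z^a\!\cdot\!\nabla z^b+O(K^{-1}).
\]

The first term is large, but its integral against $dt/t$ is zero. Indeed, at each point of $M$ and for $j=0,1$, the substitution $\sigma=\log t+w$ gives
\[
\int_0^\infty\big(\varphi^{(j)}-\varphi^{(j+1)}\big)(w)\,\frac{dt}{t^2}=-e^w\int_\R\big(e^{-\sigma}\varphi_K^{(j)}(\sigma)\big)'\,d\sigma=0 .
\]
Hence $I=O(1)$.
\end{proof}

\subsection{Strong convergence and conclusion}

We first extend the determinant formula \eqref{e:N} to non-smooth conformal factors.

\begin{pro}\label{p:rough}
For every $u\in H^2(M)$,
\[
\lim_{K\to\infty}D_K(u)=N(u)-\frac{F(u)}{1440\pi^2}.
\]
\end{pro}

\begin{proof}
Let $u^K=e^{\varepsilon\Delta}u$ with $\varepsilon=e^{-22K}$. Then $u^K\to u$ in $H^2$, and
\[
\|u^K-u\|_{L^4}\le C\|u^K-u\|_{H^1}\le Ce^{-11K}.
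\]
Moreover, by the Cauchy--Schwarz inequality,
\[
\|u^K\|^2_{L^\infty}\le C\max_x\big[(1-\Delta)^{-2}e^{2\varepsilon\Delta}\big](x,x)\le C\log(1/\varepsilon)\le CK .
\]
By \eqref{e:crude} and \eqref{e:dD}, on bounded convex subsets of $H^2$ the functional $D_K$ is Lipschitz for the $L^4$ norm, with constant $Ce^{10K}$. This holds first for smooth functions, and then for all by continuity. Hence $D_K(u)-D_K(u^K)\to0$.

Let $v$ be smooth with $\|u-v\|_{H^2}\le1$. For large $K$, Proposition \ref{p:key} applies along the segment from $v$ to $u^K$. It gives
\[
|D_K(u^K)-D_K(v)|\le C\big(\|u^K-v\|_{H^2}+K^{-1}\|u^K-v\|_{L^\infty}\big),
\]
with $C$ independent of $v$. Therefore
\[
\limsup_{K\to\infty}|D_K(u)-D(v)|\le C\|u-v\|_{H^2}.
\]
Let $v\to u$ in $H^2$. The claim follows from \eqref{e:N}, since $F$ and $N$ are continuous on $H^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:four}]
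By Proposition \ref{p:h2} we may assume that $(u_i)$ is bounded in $H^2$. It is enough to show that every subsequence has a further subsequence which is bounded in every $C^k$. So we may assume $u_i\rightharpoonup u$ in $H^2$.

The spectrum and the volume of $g_i$ are fixed, and $D_K$ is weakly continuous. Hence $D_K(u)=D_K(u_i)$ for all $i$ and $K$. Letting $K\to\infty$ and using Proposition \ref{p:rough}, we get
\[
F(u_i)-F(u)=1440\pi^2\big(N(u_i)-N(u)\big)\longrightarrow0 .
\]
Up to weakly continuous terms, $F(u)$ equals
\[
\int(\Delta u)^2+2\int\big(\Delta u+|\nabla u|^2\big)^2 .
\]
Both integrals are weakly lower semicontinuous, so each of them converges along $(u_i)$. Thus $u_i\to u$ strongly in $H^2$.

The transformation law of the curvature gives
\[
|Rm_{g_i}|^2dV_{g_i}\le C\big(1+|\nabla^2u_i|^2+|\nabla u_i|^4\big)dV_g .
\]
By strong convergence the right side is uniformly integrable. In particular $E_0(g_i)$ is bounded. Suppose that $\Lambda(g_i)\to\infty$ along a subsequence, and let $B_i$ be the balls of Proposition \ref{p:blow} b). Then
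\[
\Vol(B_i,g)^2\le\Vol(B_i,g_i)\int e^{-4u_i}\longrightarrow0 .
\]
This contradicts uniform integrability. So the curvature of $g_i$ is bounded, and by Proposition \ref{p:blow} a) so are all its covariant derivatives.

Finally, $\phi_i=e^{u_i}$ solves $L\phi_i=\frac16R_{g_i}\phi_i^3$ and is bounded in every $L^p$. Elliptic estimates bound $\phi_i$ in $C^{1,\alpha}$. Since $\int\phi_i^4$ is fixed, Harnack's inequality bounds $\phi_i$ from below. Suppose that $u_i$ is bounded in $C^{k,\alpha}$ for some $k\ge1$. The bounds on the $g_i$-covariant derivatives of $R_{g_i}$ then bound $R_{g_i}$ in $C^k(M,g)$. Schauder's estimates bound $u_i$ in $C^{k+1,\alpha}$. Induction on $k$ completes the proof.
\end{proof}

\end{document}
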